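# Sharp Constants for Bose–Einstein Condensation in the Gross–Pitaevskii Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N$ bosons on the unit torus in the Gross–Pitaevskii regime, we determine the largest and the smallest number of excitations compatible with an excess energy $K$. The error vanishes as $N\to\infty$, uniformly in $K\in[0,\infty)$. In particular, $H_N\ge E_N+4\pi^2\mathcal N_+-A_*-o(1)$, where both $4\pi^2$ and the explicit constant $A_*$ are optimal. This sharpens the optimal-rate theorem of Boccato, Brennecke, Cenatiempo and Schlein. The interaction may have a hard core, and an attractive part strictly below the threshold for many-body binding.

## 1. Introduction

A gas of $N$ bosons on the unit torus $\Lambda=[-1/2,1/2]^3$ is in the Gross–Pitaevskii regime when its Hamiltonian on $L^2_s(\Lambda^N)$ is
$$H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V_N(x_i-x_j).$$
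For a function $W$ on $\mathbb R^3$ we write $W^N=N^2W(N\cdot)$ and $W_N=\sum_{z\in\mathbb Z^3}W^N(\cdot+z)$. We regard $H_N$ as a quadratic form on the $H^1$ functions of finite energy, with minimum $E_N$. The scattering length $\mathfrak a$ is defined by
$$4\pi\mathfrak a=\inf\Big\{\int_{\mathbb R^3}|\nabla f|^2+\tfrac12Vf^2:\ 1-f\in\dot H^1(\mathbb R^3)\Big\}.\tag{1.1}$$
Let $\mathcal N_+$ count the particles outside the constant mode. For $K\ge0$, let $D_N^+(K)$ and $D_N^-(K)$ be the maximum and the minimum of $\langle\psi,\mathcal N_+\psi\rangle$ over normalized $\psi$ with $\langle\psi,H_N\psi\rangle\le E_N+K$.

For $V\ge0$, the limit $E_N/N\to4\pi\mathfrak a$ and complete condensation go back to Lieb, Seiringer and Yngvason [3, 4, 5]. Boccato, Brennecke, Cenatiempo and Schlein [1] proved, for compactly supported $0\le V\in L^3$, that
$$|E_N-4\pi\mathfrak aN|\le C,\qquad D_N^+(K)\le C(K+1).\tag{1.2}$$
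In [2] they computed $E_N$ up to $o(1)$, the low-lying spectrum and the depletion of the ground state.

The bound (1.2) has been extended to traps [6, 7], and by Reichmann and Triay [8] to non-radial integrable potentials of infinite range. Exponential moments of $\mathcal N_+$ are bounded in [9]. Condensation on larger length scales is proved in [10, 11, 12, 13], and the preprints [14] treat ground states in the thermodynamic limit. To our knowledge, the best constants in (1.2) have not been determined. The low-lying eigenstates alone do not give them, because a constraint on the mean energy allows components of high energy.

These works assume $V\ge0$. Lieb and Yngvason [3] conjectured that, for the leading order of the energy, a positive scattering length and the absence of bound states suffice. Lee [15] and Yin [16] proved this for small negative parts.

We call $V:\mathbb R^3\to(-\infty,\infty]$ *admissible* if it is measurable, even and bounded below, and $|V(x)|\le C|x|^{-3-\sigma}$ for $|x|\ge R$, with some $R,\sigma>0$. A potential $W$ *does not bind* if
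$$\sum_{j=1}^n-\Delta_{x_j}+\sum_{i<j}W(x_i-x_j)\ge0\quad\text{on }L^2(\mathbb R^{3n}),\ \text{for all }n.$$
As usual, it is equivalent to test this on symmetric functions. We call $V=V_+-V_-$ *subcritical* if $\min(V_+,h_0)-(1+\varepsilon_0)V_-$ does not bind for some $h_0,\varepsilon_0\in(0,\infty)$. Every $V\ge0$ is subcritical.

Let $\Lambda^*=2\pi\mathbb Z^3$ and $\Lambda_+^*=\Lambda^*\setminus\{0\}$. Put $e(s)=\sqrt{s^2+16\pi\mathfrak as}-s$ for $s\ge0$, and $e(s)=0$ for $s<0$. Define
$$A(\mu)=\frac12\sum_{p\in\Lambda_+^*}\big[e(p^2)-e(p^2-\mu)\big],\qquad B(\mu)=e(4\pi^2+\mu/2)-e(4\pi^2),$$
set $A_*=A(4\pi^2)$ and $B_*=B(4\pi^2)$, and let
$$F_N(\mu)=\begin{cases}A(\mu),&\mu\le4\pi^2,\\ \max\{A_*,\ (\mu-4\pi^2)N-B(\mu)\},&\mu>4\pi^2.\end{cases}$$
Finally, for $M\geq 0$ let $G_M(x)=\sum_{p\in\Lambda^*,\,|p|_\infty>M}e^{ipx}/p^2$ and $\gamma_M=\lim_{x\to0}\big[(4\pi|x|)^{-1}-G_M(x)\big]$. Set
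$$\mathcal E_0=16\pi^2\mathfrak a^2\gamma_0+\frac12\sum_{p\in\Lambda_+^*}\Big[e(p^2)-8\pi\mathfrak a+\frac{32\pi^2\mathfrak a^2}{p^2}\Big].$$

**Theorem 1.1.** *Let $V\neq0$ be admissible and subcritical. Then $\mathfrak a>0$ and, as $N\to\infty$,*
$$E_N=4\pi\mathfrak a(N-1)+\mathcal E_0+o(1).\tag{1.3}$$
*Uniformly in $K\in[0,\infty)$,*
$$D_N^+(K)=\inf_{\mu>0}\frac{K+F_N(\mu)}\mu+o(1),\qquad D_N^-(K)=\sup_{\mu<0}\frac{K+A(\mu)}\mu+o(1).\tag{1.4}$$
*In particular,*
$$H_N\ge E_N+4\pi^2\mathcal N_+-A_*-o(1),\tag{1.5}$$
*and neither $4\pi^2$ nor $A_*$ can be improved. If $K\to\infty$ and $t:=K/(4\pi^2N)\le1$, then*
$$D_N^+(K)=\frac{K+(1-t)A_*-tB_*}{4\pi^2}+o(1).\tag{1.6}$$

*Remark.* At $K=0$, both expressions in (1.4) equal $A'(0)$, the depletion found in [2]. The expansion (1.3) is known for large classes of integrable $V\ge0$ [2, 8, 17], and as an upper bound for hard spheres [18]. The main contribution here is (1.4)–(1.6), already for smooth $V\ge0$. The theorem also yields (1.2) for potentials that change sign. We do not obtain a rate for the errors $o(1)$.

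For the usual potentials, including Lennard-Jones, the hypothesis is sharp up to one value of the coupling constant.

**Proposition 1.2.** *Let $V$ be admissible, with $V\ge c>0$ near the origin. Assume one of the following:*

*(a) $V$ is bounded;*

*(b) $V=\infty$ on a ball $\{|x|<r_0\}$ and $V$ is bounded outside it;*

*(c) $V$ is bounded away from the origin and $|x|^3V(x)\to\infty$ as $x\to0$.*

*Let $V_\lambda=V_+-\lambda V_-$ and $\lambda_c=\sup\{\lambda:V_\lambda\text{ does not bind}\}$. Then $\lambda_c>0$, and $V_\lambda$ is subcritical for $0\le\lambda<\lambda_c$. For $\lambda>\lambda_c$ there are states with energy at most $-cN^3$ and $\langle\mathcal N_+\rangle=N-o(1)$.*

We make no claim at $\lambda=\lambda_c$.

Theorem 1.1 follows by convex duality from the asymptotics of a Hamiltonian with modified dispersion, stated in Section 2. Section 3 states a renormalized lower bound for states of bounded density. Section 4 reduces the problem to such states, and Section 5 evaluates the bound. Theorem 1.1 is proved in Section 6. The proofs of the renormalized bound and of the upper bound are deferred to Sections 7 and 8.

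The renormalization starts by completing squares, as in Brietzke–Fournais–Solovej [19] and Brooks [17]; see also [12]. Three further steps are needed. First, the remaining quartic term has no sign, and we control it by conjugating with the exponential of a quartic operator, a tool used in [10]. Second, we localize a smeared density in position space, where [1] localizes $\mathcal N_+$. This is compatible with hard cores and requires no prior knowledge of condensation. Third, the kinetic gap closes at $\mu=4\pi^2$, so we replace Bogoliubov's quadratic approximation by a commutator inequality.

## 2. The Tilted Hamiltonian

Let $a_p$ annihilate $\varphi_p(x)=e^{ipx}$, and put
$$n_p=a_p^*a_p,\qquad\mathcal K=\sum_pp^2n_p,\qquad X_r=N^{-1/2}\sum_je^{-irx_j}.$$
Fix $b>0$. For a real sequence $\beta$ with $\|\beta\|_\infty\le b$, let $E_N(\beta)$ be the minimum of
$$H=H_N+\sum_{p\in\Lambda^*}\beta_pn_p.$$
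With $\tau_p=p^2+\beta_p$ and $s_{k,p}=\frac12(\tau_{k+p}+\tau_{k-p})-\tau_k$, set
$$\mathcal E_N(\beta)=4\pi\mathfrak a(N-1)+\mathcal E_0+\min_{k\in\Lambda^*}\Big\{N\tau_k+\frac12\sum_{p\in\Lambda_+^*}\big[e(s_{k,p})-e(p^2)\big]\Big\}.$$

**Theorem 2.1.** *Under the assumptions of Theorem 1.1, $E_N(\beta)-\mathcal E_N(\beta)\to0$ uniformly in $\|\beta\|_\infty\le b$.*

To prove uniformity, we let $\beta$ depend on $N$ and pass to subsequences when needed. The symbol $o(1)$ refers to $N\to\infty$ with all cutoffs fixed. In Sections 2–7, constants $C$ depend only on $V$ and $b$.

We have $|s_{k,p}-p^2|\le2b$, $0\le e\le8\pi\mathfrak a$ and $0\le e'(s)\le Cs^{-2}$. The series in $\mathcal E_N(\beta)$ is therefore bounded uniformly in $k$. With
$$\Lambda_M^*=\{r\in\Lambda^*:0<|r|_\infty\le M\},\qquad \Gamma_M=16\pi^2\mathfrak a^2\gamma_M-4\pi\mathfrak a|\Lambda_M^*|,$$
the identity $\gamma_M=\gamma_0+\sum_{r\in\Lambda_M^*}r^{-2}$ gives
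$$\mathcal E_N(\beta)=4\pi\mathfrak a(N-1)+\Gamma_M+\min_k\Big\{N\tau_k+\frac12\sum_{r\in\Lambda_M^*}e(s_{k,r})\Big\}+O(M^{-1}).\tag{2.1}$$

The upper bound in Theorem 2.1 is proved in Section 8, independently of Sections 3–7. For the lower bound we add a constant to $\beta$ so that $\min_p\tau_p=0$. The upper bound then gives
$$E_N(\beta)\le4\pi\mathfrak aN+C.\tag{2.2}$$

The next lemma is proved in Appendix A.

**Lemma 2.2.** *For $h\in[h_0,\infty]$, problem (1.1) for $\min(V,h)$ has an even minimizer $f_h=1-w_h\ge0$, with scattering length $\mathfrak a_h>0$. Moreover, $\mathfrak a_h\to\mathfrak a$ as $h\to\infty$, and $|w_h(x)|\le C(1+|x|)^{-1}$. For $h<\infty$, the function $g_h=\min(V,h)f_h$ satisfies*
$$w_h=g_h*(8\pi|\cdot|)^{-1},\qquad\int g_h=8\pi\mathfrak a_h,\qquad\|g_h\|_1\le C.$$
*Finally, $w_\infty=\mathfrak a/|x|+o(|x|^{-1})$ and $\nabla w_\infty=\nabla(\mathfrak a/|x|)+o(|x|^{-2})$ as $|x|\to\infty$.*

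We transfer subcriticality to the torus by an averaged localization in the spirit of [20]. From now on, $U=\min(V,h_0)$.

**Lemma 2.3.** *There is $\varepsilon>0$ such that, on $L_s^2(\Lambda^n)$ for $n\le N$ and $N$ large,*
$$(1-\varepsilon)\mathcal K+\sum_{i<j}(U-\varepsilon|U|)_N(x_i-x_j)\ge-Cn.$$
*In particular, $H\ge\varepsilon\mathcal K-CN$.*

*Proof.* Choose a real $\chi\in C_c^\infty(\mathbb R^3)$ with $\sum_{z\in\mathbb Z^3}\chi^2(\cdot+z)=1$ and $(1+\varepsilon_0)\int\chi^4>1+\varepsilon_0/2$. The potential $W=U_+-(1+\varepsilon_0)U_-$ does not bind, and by scaling neither does $W^N$. For periodic $\psi$, test this with $\psi\prod_j\chi(x_j-y)$ and average over $y\in\Lambda$. We obtain
$$\mathcal K+\sum_{i<j}\sum_{z\in\mathbb Z^3}(mW^N)(x_i-x_j+z)\ge-Cn,\qquad m(x)=\int\chi^2(y)\chi^2(x+y)\,dy\in[0,1].$$
In a fixed neighbourhood of the origin, $(1+\varepsilon_0)m\ge1+\varepsilon_0/2$. Outside it, $|U^N|$ contributes at most $CN^{-1-\sigma}$ per pair, hence at most $Cn$ in total. Therefore
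$$\mathcal K+\sum_{i<j}\big(U_+-(1+\varepsilon_0/2)U_-\big)_N(x_i-x_j)\ge-Cn.$$
Multiply by $1-\varepsilon$, where $(1-\varepsilon)(1+\varepsilon_0/2)=1+\varepsilon$. ∎

## 3. Renormalization

Choose $h_N\in[h_0,\infty)$ with $|\mathfrak a_{h_N}-\mathfrak a|\le N^{-2}$. In Sections 3–7, the functions $f,w,g$ belong to $\widetilde V=\min(V,h_N)$. The Fourier transform $\hat g$ is real, even and uniformly bounded. Since $|g(x)|\le C|x|^{-3-\sigma}$ for $|x|\ge R$, we have $\hat g(r/N)\to8\pi\mathfrak a$ for each fixed $r$.

For large $L$, put $M=L^{26}$ and split $\Lambda^*$ into
$$P_L=\{|p|_\infty\le L\},\qquad P_I=\{L<|p|_\infty\le2M\},\qquad P_H=\{|p|_\infty>2M\}.$$
Let $Q=P_I\cup P_H$ and $\mathcal N_Q=\sum_{p\in Q}n_p$. For $m,n\in P_L$ define
$$\eta_{mn}(r)=\frac{\hat g(r/N)\,\mathbf 1(|r|_\infty>M)}{|m+r|^2+|n-r|^2},\qquad\alpha_{mn}=\frac{a_ma_n}N,$$
and set
$$d_p=\sum_{m,n\in P_L}\eta_{mn}(p-m)\,a^*_{m+n-p}\,\alpha_{mn},\qquad c_p=a_p+d_p.$$
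Note that $c_p=a_p$ for $p\in P_L$.

There are $O(L^6)$ pairs $(m,n)$, and $\|\eta_{mn}\|_2^2\le C/M$. Also $\|\alpha_{mn}\|\le1$ on states with at most $N$ particles. Hence $\sum_p\|d_p\psi\|^2\le CL^{12}M^{-1}\langle\mathcal N_Q+1\rangle$, where brackets denote expectations in the normalized state $\psi$. For large $L$, this implies
$$\langle\mathcal N_Q\rangle\le3\sum_{p\in Q}\|c_p\psi\|^2+L^{-2}.\tag{3.1}$$

Let $\mathcal D_T(x)=\sum_{|p|_\infty\le T}e^{ipx}$ be the Dirichlet kernel. Put $\kappa=1+|\mathcal D_L|+|\mathcal D_M|+|\mathcal D_{2M}|$, so that $\|\kappa\|_1\le C(\log L)^3$. The smeared density of a configuration and its norms are
$$\varrho(x)=\frac1{N\|\kappa\|_1}\sum_{j=1}^N\kappa(x-x_j),\qquad\Theta_q(x_1,\dots,x_N)=\|\varrho\|_{L^q(\Lambda)}.$$

**Proposition 3.1.** *Let $q\in\{3,\infty\}$ and $C_0\ge1$. Let $L$ be large depending on $C_0$, and $N$ large depending on $L$. Uniformly in normalized $\psi$ of finite energy supported in $\{\Theta_q\le C_0\}$,*
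$$\begin{aligned}\langle H_N\rangle\ge{}&4\pi\mathfrak a(N-1)+\Gamma_M+\sum_{p\notin P_H}p^2\|c_p\psi\|^2+L^2\sum_{p\in P_H}\|c_p\psi\|^2\\&+(4\pi\mathfrak a-o(1))\sum_{r\in\Lambda_M^*}\|X_r\psi\|^2-L^{1/2}\mathcal R_q-L^{-1},\end{aligned}$$
*where $\mathcal R_q=\sum_{p\in Q}|p|^{3/q}\langle n_p\rangle$.*

The proof is given in Section 7.

## 4. Localization of the Density

In each variable $x_j$, the function $\Theta_q$ is Lipschitz with constant $C_L/N$. Let $\chi_1,\chi_2$ be fixed Lipschitz functions of $\Theta_q$ with $\chi_1^2+\chi_2^2=1$. Then $|\nabla_j\chi_i|^2\le C_LN^{-2}$. The double commutator of $\chi_i$ with $\beta(-i\nabla_j)$ obeys the same bound, because $\chi_i$ oscillates by at most $C_L/N$ in $x_j$. The IMS formula gives
$$H\ge\chi_1H\chi_1+\chi_2H\chi_2-C_L/N.\tag{4.1}$$

**Lemma 4.1.** *If normalized states $\psi_N$ satisfy $\langle H\rangle\le4\pi\mathfrak aN+o(N)$, then $\|X_r\psi_N\|^2=o(N)$ for every $r\in\Lambda_+^*$.*

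*Proof.* Let $\phi=\varrho^2/\|\varrho\|_3^2$. Then $\|\phi\|_{3/2}=1$ and $\Theta_3=(N\|\kappa\|_1)^{-1}\sum_j(\kappa*\phi)(x_j)$. In the $j$-th term, omit particle $j$ from the definition of $\phi$. This changes $\phi$ by at most $C_L/N$ in the supremum norm. The Sobolev inequality in $x_j$ now yields
$$\Theta_3\le C(1+\mathcal K/N)+C_L/N.$$
By Lemma 2.3, we can therefore fix $C_0$, independent of $L$, such that for large $N$ all normalized states supported in $\{\Theta_3\ge C_0/2\}$ satisfy
$$\langle H\rangle\ge(4\pi+1)\mathfrak aN\ge4\pi\mathfrak aN+\mathfrak a\|X_r\psi\|^2.$$
For states supported in $\{\Theta_3\le C_0\}$ and large $L$, Proposition 3.1 and $\tau\ge0$ give
$$\langle H\rangle\ge4\pi\mathfrak aN+\mathfrak a\|X_r\psi\|^2-CL^{-1/2}\langle\mathcal K\rangle-C_L.$$
We bound $\mathcal K$ by Lemma 2.3 and combine the two cases with (4.1). On all states,
$$(1+CL^{-1/2})H\ge4\pi\mathfrak aN+\mathfrak a|X_r|^2-C'L^{-1/2}N-C_L.$$
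Divide by $N$, let $N\to\infty$, and then let $L\to\infty$. ∎

**Lemma 4.2.** *For fixed $L$, there are normalized states supported in $\{\Theta_\infty\le2\}$ with $\langle H\rangle\le E_N(\beta)+o(1)$.*

*Proof.* Approximating $\kappa$ uniformly by a Fejér sum, we find a finite set $S\subset\Lambda_+^*$ with
$$\Theta_\infty\le\tfrac54+N^{-1/2}\sum_{r\in S}|X_r|.$$
By Lemma 4.1, states supported in $\{\Theta_\infty\ge3/2\}$ have energy at least $(4\pi\mathfrak a+c)N$ for large $N$, with some $c>0$. The claim follows from (2.2) and from (4.1) with $q=\infty$. ∎

## 5. The Lower Bound

The following inequality does not require a kinetic gap.

**Lemma 5.1.** *Let $k\in\Lambda^*$, $r\in\Lambda_+^*$ and $t_\pm\ge0$. If $\xi$ is normalized and lies in the spectral subspace $n_k\ge(1-\delta)N$, then*
$$\langle\xi,(t_+n_{k+r}+t_-n_{k-r}+8\pi\mathfrak a|X_r|^2)\xi\rangle\ge e\Big(\frac{t_++t_-}2\Big)-C(1+t_++t_-)\sqrt\delta.$$

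*Proof.* Let $b_+=N^{-1/2}a_k^*a_{k+r}$ and $b_-=N^{-1/2}a_{k-r}^*a_k$. Then $b_+^*b_+\le n_{k+r}$ and $b_-^*b_-\le n_{k-r}+1$. For a unit vector $z\in\mathbb R^3$, put
$$Y=z_1\sqrt{t_+}\,b_++z_2\sqrt{t_-}\,b_-+z_3\sqrt{8\pi\mathfrak a}\,X_r=N^{-1/2}\sum_jy_j,$$
where $y$ is a bounded one-particle operator. By Cauchy–Schwarz, the left side of the claim is at least
$$\|Y\xi\|^2-t_-\ge\langle\xi,[Y^*,Y]\xi\rangle-t_-.$$
We have $[Y^*,Y]=N^{-1}\sum_j[y^*,y]_j$. The normalized one-particle density matrix of $\xi$ is within $C\sqrt\delta$ of $|\varphi_k\rangle\langle\varphi_k|$ in trace norm. Up to the stated error, the expectation of the commutator is thus
$$\|y\varphi_k\|^2-\|y^*\varphi_k\|^2=(z_2\sqrt{t_-}+z_3\sqrt{8\pi\mathfrak a})^2-(z_1\sqrt{t_+}+z_3\sqrt{8\pi\mathfrak a})^2=(z\cdot v)(z\cdot v'),$$
where $v=(-\sqrt{t_+},\sqrt{t_-},0)$ and $v'=(\sqrt{t_+},\sqrt{t_-},2\sqrt{8\pi\mathfrak a})$. The maximum over $z$ is $\frac12(|v||v'|+v\cdot v')=e(\frac{t_++t_-}2)+t_-$. ∎

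*Proof of the lower bound in Theorem 2.1.* Fix a large $L$ and take $\psi=\psi_N$ from Lemma 4.2. Define $t_p=\tau_p$ on $P_L$, $t_p=\tau_p-7L^{1/2}$ on $P_I$, and $t_p=1$ on $P_H$. Proposition 3.1 with $q=\infty$ and (3.1) give
$$E_N(\beta)+o(1)\ge4\pi\mathfrak a(N-1)+\Gamma_M+(1-o(1))\,\mathcal Q-2L^{-1},\tag{5.1}$$
where
$$\mathcal Q=\sum_pt_p\|c_p\psi\|^2+4\pi\mathfrak a\sum_{r\in\Lambda_M^*}\|X_r\psi\|^2.$$
All terms in $\mathcal Q$ are non-negative. By (2.2) and (3.1), both $\mathcal Q$ and $\langle\mathcal N_Q\rangle$ are at most $C_L$.

*Step 1: the state is a mixture of plane-wave condensates.* Along a subsequence, the normalized one-particle density matrices converge in trace norm. In this situation the quantum de Finetti theorem [21] gives a further subsequence and a probability measure $\nu$ on the unit sphere of $L^2(\Lambda)$ such that, for each $j$, the normalized $j$-particle density matrices converge in trace norm to $\int|u^{\otimes j}\rangle\langle u^{\otimes j}|\,d\nu(u)$.

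For $\nu$-almost every $u$, the Fourier support of $u$ lies in $P_L$. Since $\|X_r\psi\|^2/N\to0$, the Fourier coefficients of $|u|^2$ vanish on $\Lambda_M^*$. If the lexicographically largest and smallest frequencies of $u$ were different, the coefficient of $|u|^2$ at their difference would not vanish. So $u$ is a plane wave. Consequently,
$$\Big\langle\frac{n_k}N\Big(1-\frac{n_k}N\Big)\Big\rangle\to0\quad(k\in P_L),\qquad\sum_{k\in P_L}\Big\langle\frac{n_k}N\Big\rangle\to1.$$

*Step 2: separation of the condensates.* Let $\delta\in(0,1/2)$. Choose a Lipschitz function $\chi:[0,1]\to[0,1]$ that vanishes on $[0,1-\delta]$ and has $\chi(1)=1$. For $k\in P_L$, put $\chi_k=\chi(n_k/N)$ and $\psi_k=\chi_k\psi$. Then $\sum_k\chi_k^2\le1$ on states with at most $N$ particles. Since $|\chi^2(t)-t|\le C_\delta t(1-t)$, Step 1 gives $\sum_k\|\psi_k\|^2\to1$.

The operator $X_r$ changes $n_k$ by at most one, so $\|[\chi_k,X_r]\|\le C_\delta N^{-1/2}$. Hence
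$$\|X_r\psi\|^2\ge\sum_k\|X_r\psi_k\|^2-o(1).$$
For $p\in P_L$ we have $\|c_p\psi\|^2\ge\sum_k\|a_p\psi_k\|^2$.

For $p\in Q$ we use $\|c_p\psi\|^2\ge\sum_k\|a_p\psi_k+\chi_kd_p\psi\|^2$, and keep only those $k$ with $p-k\in\Lambda_M^*$. For such $k$, every term of $d_p$ has $m\ne k$, and no term increases $n_k$. Only the part of $\psi$ with $n_m\le\delta N$ contributes to that term of $\chi_kd_p\psi$. Therefore $\|\chi_kd_p\psi\|\le C_L\sqrt\delta$.

*Step 3: conclusion.* Apply Lemma 5.1 to each $\psi_k$ and each pair $\pm r\in\Lambda_M^*$. With $\tilde s_{k,r}=\frac12(t_{k+r}+t_{k-r})$, we obtain
$$\mathcal Q\ge\min_{k\in P_L}\Big\{(1-\delta)N\tau_k+\frac12\sum_{r\in\Lambda_M^*}e(\tilde s_{k,r})\Big\}-C_L\sqrt\delta-o(1).$$
Because $\min\tau=0$, a minimizer has $N\tau_k\le C_L$, and hence $|k|\le C$ for large $N$. For this $k$, we have $\tilde s_{k,r}\ge s_{k,r}$ if $|r|_\infty\le L/2$, and $\tilde s_{k,r}\ge s_{k,r}-7L^{1/2}$ for all $r\in\Lambda_M^*$. As $e'(s)\le Cs^{-2}$, replacing $\tilde s$ by $s$ costs at most $CL^{-1/2}$. By (5.1) and (2.1),
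$$E_N(\beta)\ge\mathcal E_N(\beta)-CL^{-1/2}-C_L\sqrt\delta-o(1).$$
Let $N\to\infty$, $\delta\to0$ and $L\to\infty$, in this order. ∎

## 6. Proof of Theorem 1.1

Theorem 2.1 with $\beta=0$ is (1.3). For $\mu\in\mathbb R$, let
$$\Phi_N(\mu)=\max_{\|\psi\|=1}\langle\mu\mathcal N_+-H_N+E_N\rangle.$$
This corresponds to $\beta_p=-\mu\mathbf 1(p\ne0)$. Then $s_{0,p}=p^2-\mu$, and $s_{k,p}=p^2+\frac\mu2\mathbf 1(p=\pm k)$ for $k\ne0$. For bounded $\mu$ and large $N$, only $|k|\le2\pi$ can be minimizing. Theorem 2.1 gives, locally uniformly in $\mu$,
$$\Phi_N(\mu)=\max\{A(\mu),\ (\mu-4\pi^2)N-B(\mu)\}+o(1)=F_N(\mu)+o(1).\tag{6.1}$$
For the last equality, note that the first entry is the larger one if $\mu\le4\pi^2$. For $\mu>4\pi^2$ it matters only when $\mu-4\pi^2=O(1/N)$, and there $A(\mu)=A_*+o(1)$.

In particular, $\Phi_N(4\pi^2)\to A_*$, while $\Phi_N(\mu)\to\infty$ for every $\mu>4\pi^2$. This proves (1.5) and the optimality of both constants.

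Next we show that
$$\sup_{\mu\ne0}\frac{|\Phi_N(\mu)-F_N(\mu)|}{|\mu|}\to0.\tag{6.2}$$
Fix a small $\delta>0$. The range $\delta\le|\mu|\le1/\delta$ is covered by (6.1).

Since $\Phi_N$ is convex and non-decreasing with $\Phi_N(0)=0$, the quotient $\Phi_N(\mu)/\mu$ is non-negative and non-decreasing. The function $A(\mu)/\mu$ extends continuously to $\mu=0$, and tends to zero as $\mu\to-\infty$ by dominated convergence. Monotonicity thus controls the ranges $|\mu|\le\delta$ and $\mu\le-1/\delta$, with errors that vanish as $\delta\to0$.

For $\mu\ge1/\delta$, consider
$$(\mu-4\pi^2)N-\Phi_N(\mu)=\min_{\|\psi\|=1}\langle H_N-E_N-4\pi^2N+\mu n_0\rangle.$$
This function is concave and non-decreasing. By (6.1), for large $N$ its absolute value is at most $8\pi\mathfrak a+1$ at $\mu=1/(2\delta)$ and at $\mu=1/\delta$. It is therefore $O(\delta\mu)$ for all $\mu\ge1/\delta$. The same holds for $(\mu-4\pi^2)N-F_N(\mu)=B(\mu)$. This proves (6.2).

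The set of pairs $(K,\langle\psi,\mathcal N_+\psi\rangle)$ with $\|\psi\|=1$ and $K\ge\langle\psi,(H_N-E_N)\psi\rangle$ is convex by the Toeplitz–Hausdorff theorem, and closed by Rellich's theorem. It is thus the intersection of the half-planes containing it, that is,
$$\{(K,n):\ \mu n-K\le\Phi_N(\mu)\text{ for all }\mu\in\mathbb R\}.$$
Half-planes that constrain only $n$ arise as the limits $\mu\to\pm\infty$. It follows that
$$D_N^+(K)=\inf_{\mu>0}\frac{K+\Phi_N(\mu)}\mu,\qquad D_N^-(K)=\sup_{\mu<0}\frac{K+\Phi_N(\mu)}\mu.$$
Together with (6.2), this gives (1.4).

Finally, let $K\to\infty$ with $K\le4\pi^2N$. The infimum over $\mu\le4\pi^2$ in (1.4) is then $(K+A_*)/(4\pi^2)+o(1)$. The two entries in $F_N$ cross at $\mu_N=4\pi^2+(A_*+B_*+o(1))/N$. The function $(K+F_N(\mu))/\mu$ decreases on $[4\pi^2,\mu_N]$. Beyond $\mu_N$ it equals $N-(4\pi^2N-K+B(\mu))/\mu$, which increases because $B$ is concave with $B(0)=0$. Evaluating at $\mu_N$ gives (1.6). ∎

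## 7. Analysis of the Renormalized Hamiltonian

We prove Proposition 3.1. Write $a_x=\sum_pe^{ipx}a_p$, and let $a_x^L,a_x^I,a_x^H,a_x^Q$ be the parts with momenta in $P_L,P_I,P_H,Q$. Double integrals against $U^N(x-y)$ or $\widetilde V^N(x-y)$ run over $x\in\Lambda$, $y\in\mathbb R^3$. Set
$$\mathrm{Err}=C_0(\log L)^9\mathcal R_q+L^{-2}\langle\mathcal N_Q+1\rangle.$$
Since $\langle\mathcal N_Q\rangle\le\mathcal R_q$, errors of size $C\,\mathrm{Err}$ are allowed for large $L$. Recall that $L^{24}/M=L^{-2}$.

### 7.1 Bounds on the kernels

Split $g_N=g^<+g^>$ into frequencies $|r|_\infty\le M$ and $|r|_\infty>M$. Let
$$\omega(z)=\frac1N\sum_{|r|_\infty>M}\frac{\hat g(r/N)}{2r^2}e^{irz}.$$
Then $-2\Delta\omega=g^>$ and $\|\omega\|_2^2\le CM^{-1}N^{-2}$. By Lemma 2.2,
$$N\big(w(Nz)-\omega(z)\big)=\frac12\int g(x)\Big[\frac1{4\pi|z-x/N|}-G_M(z-x/N)\Big]dx.\tag{7.1}$$
As a function of $z-x/N$, the bracket is continuous at $0$ with value $\gamma_M$. It is bounded apart from Coulomb singularities on $\mathbb Z^3\setminus\{0\}$. For $|z|\le1/4$, these singularities only meet the region $|x|\ge N/2$, which contributes $O_L(N^{-\sigma})$. So (7.1) is bounded by $C_L$ for $|z|\le1/4$, and it tends to $4\pi\mathfrak a\gamma_M$ if $z\to0$ and $N\to\infty$.

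For $|z|>1/4$ we have $|g^N(z)|+|U^N(z)|\le CN^{-1-\sigma}|z|^{-3-\sigma}$. It follows that, for fixed $k\in\Lambda^*$,
$$N^2\int_\Lambda\big[(gw)_N-\omega g_N\big]e^{-ikz}dz\to32\pi^2\mathfrak a^2\gamma_M.\tag{7.2}$$
In particular, $\sum_{|r|_\infty>M}\hat g(r/N)^2/r^2=2N^2\int\omega g_N\le CN$ for large $N$. Hence
$$|\eta_{mn}(r)|\le Cr^{-2},\qquad\sum_rr^2\eta_{mn}(r)^2\le CN.\tag{7.3}$$

Define $\omega_{mn}(z)=N^{-1}\sum_{r:\,m+r,\,n-r\in P_H}\eta_{mn}(r)e^{irz}$. Comparing coefficients, and using Cauchy–Schwarz for $|r|>N$, we get
$$\|\omega_{mn}-\omega\|_\infty\le\frac{C_L}N\Big(1+\sum_{|r|_\infty>M}\frac{|\hat g(r/N)|}{|r|^3}\Big)\le C_L\frac{\log N}N.$$
With (7.1) and the tail bound on $U^N$, this yields
$$\int_{\mathbb R^3}|U^N|\,|\omega_{mn}-w(N\cdot)|^2=o(N^{-2}),\qquad\int_{\mathbb R^3}|U^N|\,|\omega_{mn}|^2\le\frac CN.\tag{7.4}$$

### 7.2 Use of the density bound

Let $\nu$ be a positive measure on $\Lambda$. Let $S$ be the projection onto the momenta in $Q$ or in $P_H$. Then
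$$\frac1N\iint_{\Lambda^2}(\nu*\kappa)(x-y)\|a_xa_y^S\psi\|^2=N\int\Big[\frac1N\sum_{j\ge2}(\nu*\kappa)(x_j-x_1)\Big]|S_1\psi|^2.$$
If $x_2,\dots,x_N$ are such that $\psi(\cdot,x_2,\dots,x_N)\ne0$, the support condition bounds the $L^q(dx_1)$ norm of the bracket by $C_0\nu(\Lambda)\|\kappa\|_1$. By Hölder's inequality, and $H^{1/2}\subset L^3$ when $q=3$, the integral is at most $CC_0\nu(\Lambda)\|\kappa\|_1\mathcal R_q$.

The kernels of the projections onto $P_L$ and $P_I$ are bounded by $\kappa$. Therefore
$$\|a_x^L\xi\|^2,\ \|a_x^I\xi\|^2\le\|\kappa\|_1\int\kappa(x-z)\|a_z\xi\|^2dz.$$
Also $Ng^<=8\pi\mathfrak a\mathcal D_M+o(1)$, so $|g^<|\le C\kappa/N$. Taking for $\nu$ a point mass, $\kappa\,dx$ or $N|U|_N\,dx$, we conclude that
$$\iint_{\Lambda^2}|g^<(x-y)|\,\|(a_xa_y^Q+a_x^Qa_y^L)\psi\|^2\le C\,\mathrm{Err},\tag{7.5}$$
$$\iint|U^N(x-y)|\,\|(a_x^La_y^Q+a_x^Qa_y^L+a_x^Ia_y^Q+a_x^Ha_y^I)\psi\|^2\le C\,\mathrm{Err}.\tag{7.6}$$

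### 7.3 Completion of the squares

Let $P$ project onto the momenta in $P_L$, and put $\Pi=P\otimes P$ and $T=-\Delta_1-\Delta_2$. For a two-particle operator $O$, write $\langle\!\langle O\rangle\!\rangle=\langle\sum_{i<j}O_{ij}\rangle$. Define
$$\Xi_{xy}=a_xa_y-f(N(x-y))\,a_x^La_y^L.$$
Expanding the square, we find
$$\langle\!\langle\widetilde V_N\rangle\!\rangle=\frac12\iint\widetilde V^N(x-y)\|\Xi_{xy}\psi\|^2+\langle\!\langle g_N\Pi+\Pi g_N-\Pi(gf)_N\Pi\rangle\!\rangle.$$
Using $\eta_{mn}(r)=\eta_{nm}(-r)$ and normal ordering $d_p^*d_p$, we also find
$$\sum_pp^2\|c_p\psi\|^2=\langle\mathcal K\rangle+\langle\!\langle g^>\Pi+\Pi g^>+\Pi g^>T^{-1}g^>\Pi\rangle\!\rangle+\mathcal T,$$
where
$$\mathcal T=\sum_{p,m,n,m',n'}p^2\eta_{mn}(p-m)\eta_{m'n'}(p-m')\langle a_{m+n-p}\alpha_{m'n'}\psi,\ a_{m'+n'-p}\alpha_{mn}\psi\rangle.$$
By (7.3) and Cauchy–Schwarz, $|\mathcal T|\le CL^{12}M^{-2}\langle\mathcal N_Q\rangle$. Since $V\ge\widetilde V\ge U$ and $\Pi g^>\Pi=0$, the two identities imply
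$$\begin{aligned}\langle H_N\rangle\ge{}&\sum_pp^2\|c_p\psi\|^2+\frac12\iint U^N(x-y)\|\Xi_{xy}\psi\|^2+\langle\!\langle g^<\rangle\!\rangle\\&-\langle\!\langle(1-\Pi)g^<(1-\Pi)\rangle\!\rangle+\langle\!\langle\Pi[(gw)_N-g^>T^{-1}g^>]\Pi\rangle\!\rangle-C\,\mathrm{Err}.\end{aligned}\tag{7.7}$$
The term containing $1-\Pi$ is controlled by (7.5). Moreover,
$$\langle\!\langle g^<\rangle\!\rangle=\frac{\hat g(0)}2(N-1)+\frac12\sum_{r\in\Lambda_M^*}\hat g(r/N)\big(\|X_r\psi\|^2-1\big).\tag{7.8}$$

To treat the last bracket in (7.7), take $\phi=\Pi\phi$ and set $\zeta=T(\omega\phi)-g^>\phi$, where $\omega$ and $g^>$ are evaluated at $x_1-x_2$. For $\phi=\varphi_m\otimes\varphi_n$, the Fourier coefficients of $\zeta$ are $O(L|r|\,|\hat\omega(r)|)$. For general $\phi$, therefore, $\|T^{-1/2}\zeta\|^2\le CL^8M^{-1}N^{-2}\|\phi\|^2$.

We expand this norm and use $\langle\omega\phi,T\omega\phi\rangle=\int\omega g^>|\phi|^2+\int\omega^2|\nabla\phi|^2$. The result is
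$$\langle g^>\phi,T^{-1}g^>\phi\rangle\le\int\omega g^>|\phi|^2+CL^8M^{-1}N^{-2}\|\phi\|^2.$$
Up to an allowed error, the last bracket in (7.7) is thus at least $\langle\!\langle\Pi W\Pi\rangle\!\rangle$, where $W=(gw)_N-\omega g_N+\omega g^<$.

Each Fourier coefficient of $\omega g^<$ is a finite sum of terms that are $O(N^{-2})$ and non-negative for large $N$. By (7.2), for $|k|_\infty\le2L$,
$$C_L\geq N^2\widehat W(k)\ge32\pi^2\mathfrak a^2\gamma_M-o(1)>0.$$
With $Y_k=\sum_j(Pe^{-ikx}P)_j$, we have
$$\sum_{i<j}(\Pi W\Pi)_{ij}=\frac12\sum_{|k|_\infty\le2L}\widehat W(k)\big(Y_k^*Y_k+O(N)\big).$$
Keeping only $Y_0=N-\mathcal N_Q$, we obtain
$$\langle\!\langle\Pi[(gw)_N-g^>T^{-1}g^>]\Pi\rangle\!\rangle\ge16\pi^2\mathfrak a^2\gamma_M-C\,\mathrm{Err}.\tag{7.9}$$

### 7.4 The quartic term

If $V\ge0$, we can drop the term containing $\Xi$, and the proof is complete. In general, put
$$Z_{mn}=\sum_r\eta_{mn}(r)a_{m+r}a_{n-r},\qquad\mathcal B=\frac12\sum_{m,n\in P_L}\alpha_{mn}^*Z_{mn},\qquad\mathcal U_s=e^{s(\mathcal B^*-\mathcal B)}.$$
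The operator $\mathcal B$ conserves the number of particles. On states with at most $N$ particles,
$$\|Z_{mn}\xi\|\le CM^{-1/2}\|\mathcal N_Q\xi\|,\qquad\|[\alpha^*_{m'n'},\alpha_{mn}]\|\le C/N.\tag{7.10}$$
Hence $\pm[\mathcal N_Q,\mathcal B^*-\mathcal B]\le CL^6M^{-1/2}(\mathcal N_Q+1)$. By Gronwall's lemma,
$$\mathcal U_s^*(\mathcal N_Q+1)\mathcal U_s\le C(\mathcal N_Q+1),\qquad0\le s\le1.\tag{7.11}$$

*The operators $a_p$.* For $p\in P_H$, we have $[a_p,\mathcal B^*-\mathcal B]=d_p$ and $[d_p,\mathcal B^*]=0$. Writing $\mathcal U=\mathcal U_1$, we get
$$\mathcal U^*a_p\,\mathcal U-c_p=\int_0^1(1-s)\,\mathcal U_s^*[\mathcal B,d_p]\,\mathcal U_s\,ds.$$
With $l=m+n-p$, the commutator is a sum of $O(L^{12})$ terms,
$$[\mathcal B,d_p]=\frac12\sum_{m,n,m',n'}\eta_{mn}(p-m)\Big([Z_{m'n'},a_l^*]\,\alpha^*_{m'n'}\alpha_{mn}+a_l^*Z_{m'n'}[\alpha^*_{m'n'},\alpha_{mn}]\Big).$$
In the first part, $[Z_{m'n'},a_l^*]=O(M^{-2})\,a_{m'+n'-l}$. For the second part we use (7.10), together with
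$$\sum_pp^2\eta_{mn}(p-m)^2\|a_l^*\xi\|^2\le CN\|\xi\|^2,$$
which follows from (7.3) and $\|a_l^*\xi\|^2=\|\xi\|^2+\|a_l\xi\|^2$. By (7.11) and $\mathcal N_Q\le N$,
$$\sum_{p\in P_H}p^2\|(\mathcal U^*a_p\,\mathcal U-c_p)\psi\|^2\le CL^{24}M^{-1}\langle\mathcal N_Q+1\rangle\le C\,\mathrm{Err}.\tag{7.12}$$

*The pair operators.* Let $d_x^H=\sum_{p\in P_H}e^{ipx}d_p$. Then
$$[a_x^Ha_y^H,\mathcal B^*-\mathcal B]=\Omega_{xy}+d_x^Ha_y^H+d_y^Ha_x^H,\qquad\Omega_{xy}=\sum_{m,n\in P_L}e^{imx+iny}\omega_{mn}(x-y)a_ma_n.$$
Since $\|d_x^H\|\le CL^6(N/M)^{1/2}$ and $\|U^N\|_1\le C/N$,
$$\iint|U^N(x-y)|\,\|d_x^Ha_y^H\xi\|^2\le CL^{12}M^{-1}\|\mathcal N_Q^{1/2}\xi\|^2.$$
Furthermore, $\Omega_{xy}$ commutes with $\mathcal B^*$, and (7.10) gives
$$\|[\mathcal B,\Omega_{xy}]\xi\|\le CL^{12}M^{-1/2}\max_{m,n}|\omega_{mn}(x-y)|\,\|\mathcal N_Q\xi\|.$$
We apply Duhamel's formula, twice for the term $\Omega_{xy}$, and use (7.11) and the second bound in (7.4). This shows that
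$$\iint|U^N(x-y)|\,\|(\mathcal U^*a_x^Ha_y^H\mathcal U-a_x^Ha_y^H-\Omega_{xy})\psi\|^2\le C\,\mathrm{Err}.$$
By the first bound in (7.4), we can replace $\Omega_{xy}$ by $w(N(x-y))a_x^La_y^L$ at a cost $o(1)$. The difference $\Xi_{xy}-a_x^Ha_y^H-w(N(x-y))a_x^La_y^L$ is the operator in (7.6). Hence
$$\iint|U^N(x-y)|\,\|(\mathcal U^*a_x^Ha_y^H\mathcal U-\Xi_{xy})\psi\|^2\le C\,\mathrm{Err}.\tag{7.13}$$

*Conclusion.* Let $\xi=\mathcal U\psi$, and take $\varepsilon$ from Lemma 2.3. By (7.12), (7.13) and Cauchy–Schwarz,
$$\begin{aligned}&\Big(1-\frac\varepsilon2\Big)\sum_{p\in P_H}p^2\|c_p\psi\|^2+\frac12\iint U^N(x-y)\|\Xi_{xy}\psi\|^2\\&\qquad\ge(1-\varepsilon)\sum_{p\in P_H}p^2\|a_p\xi\|^2+\frac12\iint(U-\varepsilon|U|)^N(x-y)\|a_x^Ha_y^H\xi\|^2-C\,\mathrm{Err}.\end{aligned}$$
Factor the Fock space into the modes in $P_H$ and the rest. The operator on the right acts on the first factor only, which contains at most $N$ particles. There it is a compression of the operator in Lemma 2.3. So the right side is at least
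$$-C\sum_{p\in P_H}\|a_p\xi\|^2-C\,\mathrm{Err}\ge-C\sum_{p\in P_H}\|c_p\psi\|^2-C\,\mathrm{Err}.$$
For large $L$, we have $\varepsilon p^2/2-C\ge L^2$ on $P_H$. Inserting this bound, (7.8) and (7.9) into (7.7) proves Proposition 3.1. ∎

## 8. Analysis of the Trial State

We prove the upper bound in Theorem 2.1 with a Jastrow function whose range is of order one. Such functions were used in [22] to bound $E_N$ up to $O(1)$; see also [18]. In this section $f=1-w$ is the minimizer for $V$ itself, and constants may depend on the parameters fixed below.

### 8.1 Definition

Fix $M$ and numbers $S_p=S_{-p}\in(0,1)$ for $p\in\Lambda_M^*$. Let $u$ be the periodic function with Fourier coefficients
$$\hat u_0=0,\qquad\hat u_p=\frac{1-S_p}{2S_p}\quad(p\in\Lambda_M^*),\qquad\hat u_p=\frac{4\pi\mathfrak a}{p^2}\quad(|p|_\infty>M).$$
Extend $S_p=(1+2\hat u_p)^{-1}$ to all $p\ne0$. The function $\phi=\mathfrak a/|x|-u$ is smooth on the closed cube.

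Let $\chi:\mathbb R^3\to[0,1]$ be a smooth radial cutoff, equal to one for $|x|\le1/8$ and supported in $|x|<1/4$. Define the periodic function
$$J=\chi\,f(N\cdot)(1+\phi/N)+(1-\chi)(1-u/N).$$
By Lemma 2.2, for large $N$ we have $J\geq 0$ and $|1-J|\le C\min\{1,(N|x|)^{-1}\}$. Moreover,
$$N(1-J)\to u\ \text{ in }L^2\text{ and uniformly away from }0,\qquad N\nabla J\to-\nabla u\ \text{ in }L^{4/3}.\tag{8.1}$$
For the last limit, use $\nabla f\in L^2$ on $|x|\le C/N$ and dominated convergence elsewhere.

Since $f$ may exceed one, we limit the number of close pairs. Choose $R_1$ such that $w(x)\ge\mathfrak a/(2|x|)$ for $|x|\ge R_1$. Let $0\le\zeta\in C_c^\infty$ be radial, with $\zeta=1$ for $|x|\le2R_1$. Let $\vartheta$ be smooth and non-increasing, equal to one on $[0,m_0]$ and zero on $[m_0+1,\infty)$. For $N-3\le n\le N$, put
$$\vartheta_n=\vartheta\Big(\sum_{i<j\le n}\zeta(N(x_i-x_j))\Big),\qquad\Psi_n=\vartheta_n\prod_{i<j\le n}J(x_i-x_j),$$
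with differences taken in $\Lambda$.

We fix $m_0$ so large that $\{\vartheta_N\ne1\}$ has Lebesgue measure $O(N^{-20})$, even when up to three variables are frozen. To see that this is possible, merge the frozen particles into one vertex. For large $m_0$, the graph of close pairs then contains a forest with 20 edges. There are $O(N^{40})$ such forests, and each occurs on a set of measure $O(N^{-60})$.

Let $\mathbb P_n$ be the probability measure proportional to $\Psi_n^2$, with expectation $\mathbb E_n$.

### 8.2 Density fluctuations

**Lemma 8.1.** *The densities of $\mathbb P_n$ are bounded in $L^q(\Lambda^n)$ for every $q<\infty$. This remains true if, keeping the normalization, $\vartheta_n$ is replaced by the indicator of its support. Moreover, $\mathbb E_n|X_p|^2$ is bounded uniformly in $p\neq0$ and converges to $S_p$.*

*Proof.* Let $\tilde u=N(1-J)$ for $|x|\ge R_1/N$, and $\tilde u=N/2$ otherwise. Then $\tilde u\to u$ in $L^2$. Put $\widehat\Psi_n=\Psi_n\exp\big(\binom n2N^{-1}\int\tilde u\big)$.

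Let $u^{(t)}=e^{t\Delta}u$. Since $-\Delta u\ge-C$, we have $u\ge u^{(t)}-Ct$. In a small fixed neighbourhood of the origin, $\tilde u\ge\sup u^{(t)}$ for large $N$. Given $\delta>0$, we can therefore choose $t$ such that, for large $N$, the function $v=u^{(t)}-\tilde u+\int\tilde u$ satisfies
$$\int v=0,\qquad v\le\delta,\qquad\|v\|_2\le\delta.$$
On the support of $\vartheta_n$, at most $m_0+1$ pairs are closer than $R_1/N$. Since $u^{(t)}$ has non-negative Fourier coefficients, $\sum_{i<j}u^{(t)}(x_i-x_j)\ge-Nu^{(t)}(0)/2$. Hence
$$\widehat\Psi_n\le C_t\exp\Big(\frac1N\sum_{i<j}v(x_i-x_j)\Big),$$
and the same holds with the indicator in place of $\vartheta_n$.

We now use a standard decoupling. The sum over $i<j$ is twice the average, over subsets $I\subset\{1,\dots,n\}$, of the sum over $i\in I$, $j\notin I$. Put $W_I(y)=2qN^{-1}\sum_{i\in I}v(x_i-y)$. If $2q\delta\le1$, then $W_I\le1$ and $\int W_I=0$, so $\int e^{W_I}\le1+\|W_I\|_2^2$. By Jensen's inequality,
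$$\int\widehat\Psi_n^{\,q}\le C\max_I\int\exp\big(N\|W_I\|_2^2\big)\prod_{i\in I}dx_i.$$
The variable $\sqrt N\|W_I\|_2$ has mean at most $2q\delta$, and changes by at most $4q\delta/\sqrt N$ when one $x_i$ is changed. By the bounded differences inequality [23], it exceeds its mean by $z$ with probability at most $\exp(-z^2/(8q^2\delta^2))$. For small $\delta$, it follows that $\|\widehat\Psi_n\|_q$ is bounded.

Outside a set of Lebesgue measure $o(1)$, all distances exceed $N^{-3/4}$. There $\vartheta_n=1$ and
$$\log\widehat\Psi_n=-\frac12\sum_{p\ne0}\hat{\tilde u}_p\Big(|X_p|^2-\frac nN\Big)-\frac{1+o(1)}{2N^2}\sum_{i<j}\tilde u(x_i-x_j)^2.$$
The last term converges in probability to a constant, by the law of large numbers and $\tilde u^2\to u^2$ in $L^1$. The tails of the first series are uniformly small in $L^2$, since terms belonging to different pairs $\pm p$ are orthogonal.

By the central limit theorem, $(\widehat\Psi_n,X_p)$ therefore converges in law to
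$$\Big(c\,\exp\Big[-\frac12\sum_{r\ne0}\hat u_r(|Z_r|^2-1)\Big],\ Z_p\Big),\qquad c>0.$$
Here $Z_r=\overline{Z_{-r}}$ are standard complex Gaussians, otherwise independent. The $L^q$ bounds give uniform integrability. So $\|\widehat\Psi_n\|_2$ has a positive limit, and $\mathbb E_n|X_p|^2\to(1+2\hat u_p)^{-1}$. The uniform bound follows from $\int|X_p|^4\le C$. ∎

### 8.3 Reduced densities

Define
$$y(x)=e^{n\int(1-J)}\prod_{j\le n}J(x-x_j),\qquad\xi(x)=\sum_{j\le n}\Big[(1-J)(x-x_j)-\int(1-J)\Big],$$
and $s(x)^2=\xi(x)^2+\sum_{j\le n}(1-J)^2(x-x_j)$.

On the support of $\vartheta_n$, only boundedly many particles lie within $R_1/N$ of $x$, and $J\le1+C/N$ for the others. Hence $y\le C$ there. Using a Taylor expansion when $s\le1/2$, we get
$$|y-1+\xi|+|y^2-1+2\xi|\le C\min(s,s^2)\le Cs^{3/2}.\tag{8.2}$$
With respect to Lebesgue measure,
$$\int s(x)^4\,dx_1\cdots dx_n\le C\big(N^2\|1-J\|_2^4+N\|1-J\|_4^4\big)\le CN^{-2}.$$
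Lemma 8.1 and Hölder's inequality give $\mathbb E_ns(x)^3\le CN^{-3/2}$. By translation invariance, (8.1) and Lemma 8.1,
$$N\,\mathbb E_n\xi(x)\xi(x')\to c(x-x'),\qquad c(x):=\sum_{p\ne0}\hat u_p^2S_pe^{ipx},$$
uniformly in $x,x'$.

Also by translation invariance, $\mathbb E_n\xi(x)=0$, and $\bar y=\mathbb E_ny(x)^2=1+o(1)$ does not depend on $x$. Expanding each $y(z_i)^2$ around $\bar y$, we obtain for $l=2,3$, uniformly in the $z_i$,
$$\mathbb E_{N-l}\prod_{i\le l}y(z_i)^2=\bar y^{\,l}\Big[1+\frac4N\sum_{i<j\le l}c(z_i-z_j)+o(N^{-1})\Big].$$

We have $\vartheta_N\le\vartheta_{N-l}$. By the choice of $m_0$ and Lemma 8.1, replacing one cutoff by the other changes these expectations by $O(N^{-10})$. The $l$-particle marginal of $\mathbb P_N$ is therefore
$$C_{N,l}\prod_{i<j\le l}J^2(z_i-z_j)\Big[1+\frac4N\sum_{i<j\le l}c(z_i-z_j)+o(N^{-1})\Big].\tag{8.3}$$
Normalization and $\int u=\int c=0$ give $C_{N,2}=1+o(N^{-1})$ and $C_{N,3}=1+o(1)$.

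In the same way, the one-particle density matrix with trace $N$ is, uniformly in $x,x'$,
$$N-\frac N{2\bar y}\,\mathbb E_{N-1}\big(y(x)-y(x')\big)^2+o(1)=N-c(0)+c(x-x')+o(1).$$
So each $\langle n_p\rangle$ with $p\ne0$ tends to $\hat u_p^2S_p$, and their sum tends to $c(0)$. By Scheffé's lemma,
$$\sum_{p\ne0}\big|\langle n_p\rangle-\hat u_p^2S_p\big|\to0.\tag{8.4}$$

### 8.4 The energy

We first compute $I_N=\int_\Lambda(2|\nabla J|^2+V_NJ^2)$. On the cube, write $J=f(N\cdot)+\phi_N/N$. Then $\phi_N\to\phi$ in $H^1(\Lambda)$ and uniformly near $\partial\Lambda$.

Near the origin, $\phi_N=f(N\cdot)\phi$ is an allowed variation in (1.1). The Euler–Lagrange equation thus reduces the cross term to a boundary integral. Moreover, $\int_{\mathbb R^3\setminus\Lambda}V^N(J^2-f(N\cdot)^2)=O(N^{-2-\sigma})$ and $\int_\Lambda V^N\phi_N^2\to0$. With $v_0=\mathfrak a/|x|$, we obtain
$$\frac{N^2}2\Big(I_N-\frac{8\pi\mathfrak a}N\Big)\to-\int_{\mathbb R^3\setminus\Lambda}|\nabla v_0|^2-2\oint_{\partial\Lambda}\phi\,\partial_nv_0+\int_\Lambda|\nabla\phi|^2=4\pi\mathfrak a\,\phi(0)+\int_\Lambda u\Delta\phi.$$
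The equality follows from Green's formula and $\oint_{\partial\Lambda}u\,\partial_nu=0$. Since
$$\phi(0)=4\pi\mathfrak a\gamma_M-\sum_{p\in\Lambda_M^*}\hat u_p,\qquad\Delta\phi=\sum_{|p|_\infty\le M}(p^2\hat u_p-4\pi\mathfrak a)e^{ipx},$$
we conclude that
$$\binom N2I_N=4\pi\mathfrak a(N-1)+16\pi^2\mathfrak a^2\gamma_M+\sum_{p\in\Lambda_M^*}\big(p^2\hat u_p^2-8\pi\mathfrak a\hat u_p\big)+o(1).\tag{8.5}$$

Apart from derivatives of $\vartheta_N$, the energy of $\Psi_N/\|\Psi_N\|$ consists of a two-body and a three-body term. The functions $N(2|\nabla J|^2+V_NJ^2)$ are bounded in $L^1$ and concentrate at the origin, with integral tending to $8\pi\mathfrak a$. By (8.3), the two-body term is
$$\binom N2I_N+16\pi\mathfrak a\,c(0)+o(1).$$

Let $b_N=NJ\nabla J$. Then $\int b_N=0$ and $b_N\to-\nabla u$ in $L^{4/3}$. The three-body term is
$$(1+o(1))\,N\iint b_N(x)\cdot b_N(x')\,J^2(x-x')\Big[1+\frac4N\big(c(x)+c(x')+c(x-x')\big)+o(N^{-1})\Big].$$
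Write $J^2=1+(J^2-1)$, where $N(J^2-1)\to-2u$ in $L^2$. In the part where $J^2$ is replaced by one, the terms $1$, $c(x)$ and $c(x')$ integrate to zero. By Young's inequality, the three-body term converges to
$$\iint\nabla u(x)\cdot\nabla u(x')\,(4c-2u)(x-x')=\sum_{p\ne0}p^2\hat u_p^2(S_p-1).$$
Here we used $4\hat u_p^2S_p-2\hat u_p=S_p-1$.

Finally, $|\nabla\vartheta_N|^2\le CN^5$, and $\nabla\vartheta_N$ vanishes outside a set of measure $O(N^{-20})$. By Lemma 8.1, its square contributes $O(N^{-5})$. The cross term is negligible too, because the remaining kinetic energy is $O(N)$. Adding these contributions and using (8.5), we find
$$\langle H_N\rangle=4\pi\mathfrak a(N-1)+\Gamma_M+\sum_{p\in\Lambda_M^*}\big[p^2\hat u_p^2S_p+4\pi\mathfrak aS_p\big]+O(M^{-1})+o(1).\tag{8.6}$$
The term $O(M^{-1})$ does not depend on the chosen $S_p$.

### 8.5 Proof of the upper bound in Theorem 2.1

The minimizing $k$ in (2.1) stays bounded. Along a subsequence it is constant and $\beta$ converges pointwise. Multiplying $\Psi_N$ by $\exp(ik\sum_jx_j)$ shifts all momenta by $k$ and adds $Nk^2$ to the kinetic energy. By (8.4) and (8.6),
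$$E_N(\beta)\le4\pi\mathfrak a(N-1)+\Gamma_M+N\tau_k+\sum_{p\in\Lambda_M^*}\Big[s_{k,p}\frac{(1-S_p)^2}{4S_p}+4\pi\mathfrak aS_p\Big]+O(M^{-1})+o(1).$$
For $s>0$, the minimum of $s(1-S)^2/(4S)+4\pi\mathfrak aS$ over $S\in(0,1)$ is $e(s)/2$. For $s\le0$, the infimum is at most $0=e(s)/2$. Choose the $S_p$ almost optimally for the limiting values of $s_{k,p}$, compare with (2.1), and let $M\to\infty$. ∎

## Appendix A. The Scattering Function

*Proof of Lemma 2.2.* Write $\mathcal S_W(w)=\int|\nabla w|^2+\frac12W(1-w)^2$. Subcriticality for two particles gives $-2\Delta+U\ge-c\Delta$ with $c>0$. Since $U\in L^1\cap L^\infty$, the functional $\mathcal S_{\min(V,h)}$ is strictly convex, lower semicontinuous and coercive on $\dot H^1$, uniformly in $h\ge h_0$.

Its minimizer $w_h$ is unique, hence even. Comparison with $|f_h|$ shows that $f_h\ge0$. Comparison with an $f$ vanishing on $\{|x|\le R\}$ shows that $w_h$ is bounded in $\dot H^1$. Lower semicontinuity and monotone convergence give $\mathfrak a_h\to\mathfrak a$ and $w_h\rightharpoonup w_\infty$.

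For $h<\infty$, the Euler–Lagrange equation is $-2\Delta w_h=g_h$. So $w_h=g_h*(8\pi|\cdot|)^{-1}$, and testing the equation with $w_h$ gives $\int g_h=8\pi\mathfrak a_h$. The negative part $V_-f_h$ of $g_h$ is bounded in $L^1\cap L^6$. Therefore $\|g_h\|_1\le C$ and $f_h\le C$.

It follows that $|g_h(x)|\le C|x|^{-3-\sigma}$ for $|x|\ge R$, and then $|w_h|\le C(1+|x|)^{-1}$. The measures $g_h\,dx$ are tight. Thus $w_\infty$ is the convolution of $(8\pi|\cdot|)^{-1}$ with a finite measure of mass $8\pi\mathfrak a$ that obeys the same tail bound. This gives the asymptotics of $w_\infty$ and $\nabla w_\infty$.

To prove $\mathfrak a_h>0$, let $W=U_+-(1+\varepsilon_0)U_-$. We test the absence of binding with a quasi-free state, as in the upper bound of [24]. Take real $v,\chi\in C_c^\infty$, with $v$ even and $\chi\neq0$. Let the state have condensate $\phi=\sqrt\rho\,\chi(\cdot/\ell)$, pairing kernel $\alpha(x,y)=-\phi(x)v(x-y)\phi(y)$, and truncated one-particle density matrix $\gamma=\alpha^2$. It exists because $\alpha$ and $\gamma$ commute and $\alpha^2\le\gamma(1+\gamma)$.

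By Wick's theorem, its energy divided by $\ell^3$ tends to $\rho^2\,\mathcal S_W(v)\int\chi^4+O(\rho^3)$ as $\ell\to\infty$. Letting $\rho\to0$ gives $\mathcal S_W(v)\ge0$, and by density this holds for all even $v\in\dot H^1$.

The choice $v=0$ shows that $U_+\ne0$, since $V\ne0$. Hence $\min\mathcal S_{U_+}>0$. The identity $(1+\varepsilon_0)\mathcal S_U=\mathcal S_W+\varepsilon_0\mathcal S_{U_+}$ now gives $\mathfrak a_h\ge\mathfrak a_{h_0}>0$. ∎

## Appendix B. Proof of Proposition 1.2

We work on $\mathbb R^{3n}$, with kinetic energy $\mathcal K$ and $\Sigma[W]=\sum_{i<j}W(x_i-x_j)$. All constants are independent of $n$. Let $v(x)=(1+|x|)^{-3-\sigma/2}$.

*Step 1: weak attraction.* We show that
$$\Sigma[v]\le C\big(\mathcal K+\Sigma[\min(V_+,1)]\big),\tag{B.1}$$
which implies $\lambda_c>0$. For related bounds with finite range, see [15, 16].

Let $S_\ell$ count the pairs that lie in a common dyadic cube of side $\ell$. We claim that
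$$S_{2\ell}\le8(1+\delta)S_\ell+C_\delta\ell^2\mathcal K.$$
Fix the assignment of particles to cubes of side $2\ell$. For a cube with more than $n_0(\delta)$ particles, the bound follows by counting pairs in its eight subcubes. In any other cube $\mathcal C$, apply to each pair $(i,j)$ the Poincaré inequality
$$\int_{\mathcal C}|\psi|^2dx_i\le8(1+\delta)\int_{\mathcal C'}|\psi|^2dx_i+C_\delta\ell^2\int_{\mathcal C}|\nabla_i\psi|^2dx_i,$$
where $\mathcal C'$ is the subcube containing $x_j$. This proves the claim.

Iterate from a scale $\ell_0$ with $S_{\ell_0}\le C\Sigma[\min(V_+,1)]$, and average over translations of the grid. Summing over dyadic scales with $1+\delta<2^{\sigma/2}$ gives (B.1).

*Step 2: removal of close particles.* Let $0<r<r'$. Let $t_i$ be the distance from $x_i$ to its nearest neighbour, and $\mathcal M=\{i:t_i<r'\}$. Divide space into cubes of diameter $r'/2$, and let $m_\alpha$ be the number of particles of $\mathcal M$ in cube $\alpha$. That cube contains at most $1+m_\alpha$ particles, and $\sum_\alpha m_\alpha^2\le4\Sigma[\mathbf 1_{|x|<r'}]$. Young's inequality gives
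$$\sum_{i\in\mathcal M}\sum_{j\ne i}v(x_i-x_j)\le C(1+r'^{-3})\,\Sigma[\mathbf 1_{|x|<r'}].\tag{B.2}$$

Suppose that $W$ does not bind, is bounded for $|x|\ge r$, and has $W_-\le Cv$. Let $\theta$ equal $0$ on $[0,r]$ and $\pi/2$ on $[r',\infty)$, and be linear in between. For $S\subset\{1,\dots,n\}$, put
$$\chi_S=\prod_{i\in S}\sin\theta(t_i)\prod_{i\notin S}\cos\theta(t_i).$$
Then $\sum_S\chi_S^2=1$ and $\sum_S|\nabla\chi_S|^2\le C(r'-r)^{-2}|\mathcal M|$.

Apply the absence of binding to the particles of $S$ in the state $\chi_S\psi$, and sum over $S$. The pair $(i,j)$ receives the weight $\sin^2\theta(t_i)\sin^2\theta(t_j)$. This weight vanishes if $|x_i-x_j|\le r$, and equals one if $i,j\notin\mathcal M$. By (B.2),
$$\mathcal K+\Sigma[W\mathbf 1_{|x|\ge r}]\ge-C\big[1+(r'-r)^{-2}+r'^{-3}\big]\Sigma[\mathbf 1_{|x|<r'}].\tag{B.3}$$

*Step 3: subcriticality.* Let $\lambda<\lambda'<\lambda_c$. It suffices to find, for every $\delta>0$, some $h<\infty$ with
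$$(1+C\delta)\big(\mathcal K+\Sigma[\min(V_+,h)]\big)\ge\lambda'\Sigma[V_-].\tag{B.4}$$
In case (a) this is immediate. In case (c), use (B.3) with $W=V_{\lambda'}$ and $r'=2r$ small.

In case (b), use (B.3) with $W=s^2V_{\lambda'}(s\,\cdot)$, $r=r_0/s$ and $r'=r_0$, where $s\in(1,2)$. Any multiple of $\Sigma[\mathbf 1_{|x|<r_0}]$ is absorbed by taking $h$ large. Outside the core,
$$W\le V_{\lambda'}+\delta v+Y,$$
where $Y\ge0$ is bounded, is supported in a ball whose radius $R_\delta$ is independent of $s$, and satisfies $\|Y\|_{3/2}\to0$ as $s\to1$.

Pairs in $\Sigma[Y]$ that meet $\mathcal M$ are controlled by (B.2). For the others, fix $i$ and consider those $j$ whose distance to all particles other than $i$ is at least $r_0$. This condition does not involve $x_i$, and the balls $B(x_j,R_\delta)$ have bounded overlap. The Sobolev inequality in $x_i$ on these balls bounds the contribution by $C_\delta\|Y\|_{3/2}(\mathcal K+\Sigma[v])$. For $s$ close to one, (B.1) gives (B.4).

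*Step 4: binding.* For $\lambda>\lambda_c$, some symmetric $n$-particle state has negative energy, and by a cutoff we may take it compactly supported. Place $\lfloor N/n\rfloor$ copies, scaled by $1/N$, at mutual distances at least $cN^{-1/3}$. Put the remaining particles in equally separated balls of radius $1/N$, and symmetrize.

Each copy has energy $-cN^2$. The remaining particles and the interactions between copies contribute $O(N^2)$. So the total energy is at most $-cN^3$. The one-particle density is supported in a set of volume $O(N^{-2})$, and therefore $\langle n_0\rangle=O(N^{-1})$. ∎
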